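\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Tc}{\mathcal T}
\newcommand{\Gc}{\mathcal G}
\newcommand{\rRP}{r_{\rm RP}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\tr}{\operatorname{tr}}

\title{Ruelle--Pollicott resonances and the weak-dissipation limit\\ for typical Floquet quantum circuits}
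\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 2002, Prosen proposed that a chaotic quantum lattice system relaxes through discrete Ruelle--Pollicott resonances, as a hyperbolic map does. Mori later predicted that the spectral gap of the weakly dissipative system converges to the rate of the leading resonance, provided the volume is sent to infinity before the dissipation is removed.

We prove both predictions for translation-invariant Floquet circuits on $\Z^d$, $d\ge4$, for an open set of gates which contains most gates once the local dimension is large. In every dimension $d\ge2$ we prove that the gap stays open as the dissipation vanishes. The gate is fixed, and no solvability or averaging is involved. The noise is written as an average, as in the analysis of noisy CAT maps by Blumenthal and Huynh.
\end{abstract}

\section{Introduction}\label{sec:intro}

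Let $d\ge2$, $q\ge2$ and $k=d+1$. At each site of $\Z^d$ place $k$ qudits $\C^q$, one in each of the \emph{lanes} $j=0,\dots,d$, and fix a gate $U\in\mathrm U(q^k)$. In one time step, $U$ acts at every site, and then the qudit in lane $j$ moves from $x$ to $x+e_j$, where $e_0=0$. For $d=1$ this rule would be the usual brickwork circuit, seen in a moving frame. We write $\Lc$ for the induced map on local operators: conjugation by the gates, followed by the relabelling of qudits. It is unitary for $\langle A,B\rangle=\tau(A^*B)$, where $\tau$ is the normalized trace.

Fix an orthonormal basis of $q\times q$ matrices containing the identity. A \emph{string} is a tensor product of basis elements with finitely many factors, and at least one, different from the identity. The number of such factors is its \emph{weight} $N$. Strings form an orthonormal basis of the Hilbert space $\Hc$ of traceless observables. Adding depolarizing noise of strength $\kappa\ge 0$ on each qudit gives
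\begin{equation}\label{eq:model}
\Lc_\kappa=e^{-\kappa N}\Lc .
\end{equation}
Let $r(\kappa)$ be the spectral radius of $\Lc_\kappa$ on $\Hc$, and $r_L(\kappa)$ that of the same system on $(\Z/L\Z)^d$. The number $-\log r_L(\kappa)$ is the \emph{Liouvillian gap}. Two effects compete in \eqref{eq:model}:
\begin{itemize}
\item[(i)] a chaotic $\Lc$ carries operators from low weight to high weight;
\item[(ii)] the noise removes operators of weight $\gtrsim1/\kappa$ and hardly affects the others.
\end{itemize}
For fixed $L$ the weight is bounded, so $r_L(\kappa)\to1$ as $\kappa\to0$. In infinite volume, (i) should keep feeding (ii) at a rate intrinsic to $\Lc$.

To define that rate, let $A,B$ be local and traceless, let $B_x$ be the translate of $B$ by $x$, and put
\[
c_{A,B}(n,\xi)=\sum_{x\in\Z^d}e^{-i\xi\cdot x}\langle B_x,\Lc^nA\rangle,\qquad
\rRP=\sup_{A,B,\xi}\ \limsup_{n\to\infty}|c_{A,B}(n,\xi)|^{1/n},
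\]
where $\xi\in\T^d$ is the quasi-momentum. Prosen \cite{P02} proposed that, for chaotic systems, $\sum_nz^{-n}c_{A,B}(n,\xi)$ continues meromorphically into the unit disc, and that its poles, the \emph{Ruelle--Pollicott resonances}, are limits of eigenvalues of truncations of $\Lc$. Mori \cite{M24} predicted that weak noise reveals the leading resonance:
\begin{equation}\label{eq:mori}
\lim_{\kappa\to0}\ \lim_{L\to\infty}r_L(\kappa)=\rRP<1 .
\end{equation}
Our aim is to prove these statements for a class of gates which is open and is not solvable by design.

\subsection{Statement of results}

The following example gives the one explicit piece of spectral information that we need.

\begin{example}[The light ray]\label{ex:ray}
For a traceless one-qudit operator $A$ in lane $0$, let $M_UA$ be the normalized partial trace of $UAU^*$ over the other lanes. Whatever leaves a site never comes back to it. Hence, for traceless $A,B$ on the lane-$0$ qudit at the origin,
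\[
\langle B,\Lc_\kappa^nA\rangle=e^{-\kappa n}\langle B,M_U^nA\rangle .
\]
Thus $r(\kappa)\ge e^{-\kappa}\mu(U)$, where $\mu(U)$ is the spectral radius of $M_U$. The real-analytic function $U\mapsto\tr M_U$ is nonzero at $U=1$. So it is nonzero, and $\mu(U)>0$, on an open set of full Haar measure. For $U=1$ the weight is conserved and $r(\kappa)=e^{-\kappa}$, so some hypothesis is needed for \eqref{eq:mori}.
\end{example}

Our hypothesis concerns a single gate. Let $E_j$ be the orthogonal projection onto those operators at one site which act as the identity in lane $j$.

\begin{definition}\label{def:delta}
Let $\delta(U)$ be the maximum over $0\le i,j\le d$ of the norm of $E_j\Ad_UE_i$ on traceless operators, where $\Ad_UA=UAU^*$. With $\delta_0(d)>0$ as in Section \ref{sec:profiles}, put
\[
\Gc=\{U\in\mathrm U(q^k):\ \delta(U)<\delta_0(d),\ \tr M_U\neq0\}.
\]
\end{definition}

\begin{proposition}\label{prop:haar}
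The set $\Gc$ is open, and its Haar measure tends to $1$ as $q\to\infty$. Indeed, $\delta(U)\le C_d(\log q)^2/q$ with probability tending to $1$.
\end{proposition}

The first theorem says that the two limits in \eqref{eq:mori} do not commute.

\begin{theorem}\label{thm:gap}
Let $d\ge2$ and $U\in\Gc$. For every $\kappa>0$ we have $r_L(\kappa)\to r(\kappa)$ as $L\to\infty$, and
\[
0<e^{-\kappa}\mu(U)\le r(\kappa)\le4\,\delta(U)^{1/240}\le\tfrac12 .
\]
\end{theorem}

Our main theorem identifies the limit. A \emph{damping} is a function $f:\N\to[0,1]$ with $f(m)\to0$ as $m\to\infty$; we put $\Lc_f=f(N)\Lc$. Depolarizing noise is one example, and sharp truncation at a given weight is another. We write $\Lc_f(\xi)$ for the fibre of $\Lc_f$ at quasi-momentum $\xi$.

\begin{theorem}\label{thm:main}
Let $d\ge4$ and $U\in\Gc$. Then $0<\rRP<1$, and the following hold.
\begin{itemize}
\item[(a)] For each $\xi$, the series $\sum_{n\ge0}z^{-n}c_{A,B}(n,\xi)$ continue meromorphically to $|z|>\rRP^2$. The set $\operatorname{Res}(\xi)$ of all their poles, as $A,B$ vary, is finite in $|z|\ge\rho$ for each $\rho>\rRP^2$. If it avoids the circle $|z|=\rho$, then there are polynomials $p_\lambda$, depending on $A,B,\xi$, with
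\[
c_{A,B}(n,\xi)=\sum_{\lambda\in\operatorname{Res}(\xi),\ |\lambda|>\rho}p_\lambda(n)\lambda^n+O(\rho^n).
\]
\item[(b)] For some $\xi$, the set $\operatorname{Res}(\xi)$ contains a point of modulus $\rRP$.
\item[(c)] Let $f_j$ be dampings with $f_j\to1$ pointwise. Given $\rho>\rRP^2$, for large $j$ the spectrum of each $\Lc_{f_j}(\xi)$ in $|z|>\rho$ consists of isolated eigenvalues of finite multiplicity. For $|\lambda|>\rRP^2$, the distance from $\lambda$ to $\spec\Lc_{f_j}(\xi)$ tends to $0$ if $\lambda\in\operatorname{Res}(\xi)$, and has positive lower limit otherwise.
\item[(d)] The spectral radius of $\Lc_{f_j}$ on $\Hc$ tends to $\rRP$. In particular, \eqref{eq:mori} holds.
\end{itemize}
\end{theorem}

\subsection{Discussion and earlier work}

Evidence for the predictions includes the numerical work in \cite{P02,M24,Z24}, arguments based on operator spreading \cite{JHG,ZNK}, and averaged computations at large local dimension \cite{YS}. Kim, Kim and Lee \cite{KKL} recently bounded the gap for Clifford circuits doped with random one-qubit gates. For dual-unitary circuits, correlations are given exactly by light-ray channels like $M_U$ \cite{BKP}, and thermalization is known for many Clifford automata \cite{KR}. These two classes are fine-tuned. Kos, Bertini and Prosen \cite{KBP} asked whether the chaotic behaviour of dual-unitary circuits is stable, as that of CAT maps is; their rigorous results concern dilute perturbations in the presence of random fields. We know of no earlier proof that resonances exist, or that \eqref{eq:mori} holds, for an open set of gates.

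Our argument has parallels with the treatment of pulsed diffusions by Blumenthal and Huynh \cite{BH}, which builds on \cite{BT,KL}. They sort Fourier modes by shell and by stable or unstable cone, and show that transitions against the cone dynamics are small. They make the estimate uniform in the diffusivity by writing the noise as an average of deterministic maps with the same cones. Stability of the spectrum then follows from a Lasota--Yorke inequality. Here strings play the role of Fourier modes. The position of the edge of a string is analogous to a shell, and the two cones to an advancing and a retreating edge. Smallness of $\delta(U)$ suppresses the transition from advancing to retreating. Following \cite{BH}, we write noise, and the other constraints we impose, as averages of unitaries which leave $\delta(U)$ unchanged. In place of an anisotropic norm we use a Schur complement onto low weights.

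A new difficulty is that this suppression is by a fixed factor $\delta(U)$, whatever the size of the string. We therefore have to find many suppressed transitions in each history without resolving its interior. For this we combine a contour argument, in the tradition of Peierls and Toom \cite{T} and of fault-path expansions \cite{TB}, with a smoothing estimate in the sense of Kato \cite{K}. Definition \ref{def:delta} is a quantum expander condition \cite{H}. The threshold $\rRP^2$ arises as in the HVZ theorem \cite{RS}. The picture of correlations as sums over operator histories, and the special role of light-like fronts in higher dimensions, appear for random circuits in \cite{NVH,NRVZ}.

Our results have limits. The local dimension must be very large, and we have not optimized any constant. Openness refers to perturbations of the gate. We do not prove Theorem \ref{thm:main} for $d=2,3$ (see Remark \ref{rem:dim}), and we prove nothing for $d=1$.

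\subsection*{Plan of the paper}

Section \ref{sec:background} sets up the notation and treats the limit $L\to\infty$. Section \ref{sec:profiles} bounds the cost of spending time at high weight and proves Theorem \ref{thm:gap}. Theorem \ref{thm:main} is proved in Section \ref{sec:res}. A planar contraction estimate is deferred to Appendix \ref{app:planar}, and Proposition \ref{prop:haar} to Appendix \ref{app:haar}.

\section{Background}\label{sec:background}

\noindent{\bf Notation.} We write $\Pi_m$ for the projection onto weight $m$, and put $P_K=\Pi_1+\dots+\Pi_K$ and $Q_K=1-P_K$. The \emph{entries} of an operator are its matrix elements between strings. Distances are taken in $\ell^\infty$. Unless stated otherwise, constants may depend on $d,q,U$, but not on $n$, $L$ or $\xi$.

\medskip
\noindent{\bf Histories.} Label the gate acting at site $x$ at time $t\ge0$ by $v=(t-\sum_ix_i,x_1,\dots,x_d)\in\Z^k$. Lane $j$ is then a \emph{wire} which increases the $j$-th coordinate of $v$ by one. Each wire carries the space of $q\times q$ matrices. We call the identity the \emph{vacuum} and write $E$ for the projection onto it. Inserting $1=E+(1-E)$ on every wire expresses $\langle\sigma',\Lc^n\sigma\rangle$ as a finite sum of amplitudes of \emph{histories}, in which each wire is inactive ($E$) or active ($1-E$). A gate is active if one of its wires is.

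The map $\Ad_U$ preserves the vacuum and its orthogonal complement. So the amplitude vanishes unless each active gate has an active input and an active output, and we consider only such histories. In them, every active gate lies on a directed active path from $\sigma$ to $\sigma'$, and the weight changes by a factor of at most $k$ in each step.

\medskip
\noindent{\bf Fibres.} Anchor a string at the coordinatewise minimum of its sites. Then $\Hc=\ell^2(\Z^d)\otimes\Kc$, where $\Kc$ is spanned by the strings anchored at $0$. One step moves the anchor by an element of $\{0,1\}^d$. Hence any finite product $T$ of copies of $\Lc$ and bounded translation-invariant diagonal operators has fibres $T(\xi)$ on $\Kc$ which are trigonometric polynomials in $\xi$. In particular $\|T\|=\max_\xi\|T(\xi)\|$ and $\spec T=\bigcup_\xi\spec T(\xi)$. For strings $A,B\in\Kc$ we have $c_{A,B}(n,\xi)=\langle B,\Lc(\xi)^nA\rangle$.

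\subsection{Elementary estimates}

Fix $K$. Let $\chi_m\le P_K$ project onto the strings whose support splits into two nonempty parts at distance greater than $m$. The remaining strings of weight at most $K$ have diameter at most $Km$. So $P_K-\chi_m$ has finite rank in each fibre.

\begin{lemma}\label{lem:schur}
The following hold on $\Z^d$ and on all tori.
\begin{itemize}
\item[(a)] Suppose the entries of $T=\Pi_{N'}T\Pi_N$ have modulus at most $b$, and vanish unless the two strings are joined by a history of $n$ steps. Then $\|T\|\le b\,(n+N+N')^{C(N+N')}$.
\item[(b)] Let $b_n$ bound the entries of $P_K\Lc_\kappa^nP_K$. Then $\|P_K\Lc_\kappa^nP_K\|\le(n+2)^{C_K}b_n$, and
\[
\|P_K\Lc_\kappa^n\chi_m\|\le(n+2)^{C_K}b_n^2\qquad(0\le n\le m).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Each site of either string is within distance $n$ of the other string. Count the nonzero entries in a row or column and apply Schur's test. For the last bound, the two parts of a string in the range of $\chi_m$ have disjoint light cones. So each nonzero entry is a product of two entries of $P_K\Lc_\kappa^nP_K$.
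\end{proof}

For any operator $T$ and complementary projections $P,Q$, splitting at the first and last visits to $P$ gives
\begin{equation}\label{eq:visit}
T^n=(QT)^nQ+\sum_{0\le s\le t\le n}(QT)^{n-t}\,PT^{t-s}P\,(TQ)^s .
\end{equation}
Since $\|Q_K\Lc_\kappa\|\le e^{-\kappa K}$, Lemma \ref{lem:schur} and \eqref{eq:visit} give the following criterion:
\begin{equation}\label{eq:criterion}
\text{if $e^{-\kappa K}\le\rho$ and the entries of $P_K\Lc_\kappa^nP_K$ are uniformly $O(\rho^n)$, then $r(\kappa)\le\rho$.}
\end{equation}

\subsection{The infinite-volume limit}

\begin{lemma}\label{lem:volume}
For every gate and every $\kappa>0$, $r_L(\kappa)\to r(\kappa)$ as $L\to\infty$.
\end{lemma}

\begin{proof}
Write $r=r(\kappa)\le e^{-\kappa}$, and let $T$ be $\Lc_\kappa$ on the torus. Take $\rho\in(r,1)$ and $K$ with $e^{-\kappa K}\le\rho^2$. If $L>K(m+1)+1$, the $m$-step light cone of a string of weight at most $K$ misses a residue class in each coordinate. The nonzero entries of $P_KT^nP_K$, $n\le m$, are then entries of the infinite system, so they are $O(\rho^n)$. By \eqref{eq:visit}, $\|T^m\|\le C(m+2)^C\rho^m$ for such $L$, with $C$ independent of $m$. Hence $\limsup_Lr_L(\kappa)\le r$.

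Suppose that $r_L(\kappa)\le\rho_0<r$ along a sequence of $L$. Choose $\rho$ as above with $\rho^2<r$, and then $\max(\rho_0,\rho^2)<\rho_1<\rho_2<r$. In \eqref{eq:visit}, split the projection at the first visit as $\chi_m+(P_K-\chi_m)$. This gives $T^m=S+R$, where $\|S\|\le C(m+2)^C\rho^{2m}$ by Lemma \ref{lem:schur}(b). The rank of $R$ in each fibre is bounded independently of $L$. Fix $m$ so that $\|S\|\le\rho_1^m$ for all large $L$.

In each fibre, $\det(1-(z-S)^{-1}R)$ is holomorphic and nonzero for $|z|>\rho_1^m$, and equals $1$ at infinity. It is bounded, uniformly in $L$ and in the fibre, on each smaller exterior disc. By Harnack's inequality its modulus is uniformly bounded below on $|z|=\rho_2^m$. By Cramer's rule, $(z-T^m)^{-1}$ is uniformly bounded there. Thus $\|T^n\|\le C\rho_2^n$ for all $n$, uniformly along the sequence. The entries of the infinite system inherit this bound, and \eqref{eq:criterion} gives $r\le\rho_2$, a contradiction.
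\end{proof}

\section{The cost of high weight}\label{sec:profiles}

Put $J=\binom k2$ and $\theta=1600\,\delta^{1/40}$, and define $\delta_0(d)$ as the value of $\delta$ at which $\theta=4^{-kJ}$. Throughout this section, $\delta(U)\le\delta$ and $0<\delta\le\delta_0(d)$.

\subsection{Planar slices}

A \emph{planar network} has vertices $(t,y)\in\Z^2$, with $0\le t<n$ and $t+y$ of fixed parity. Each vertex has input legs SW, SE, \emph{in}, and output legs NW, NE, \emph{out}. The NE leg of $(t,y)$ is the SW leg of $(t+1,y+1)$. Its NW leg is the SE leg of $(t+1,y-1)$. We call \emph{in} and \emph{out} the \emph{transversal} legs.

Each leg carries a finite-dimensional Hilbert space with a unit vacuum vector. Each vertex $v$ carries a vacuum-preserving unitary $G_v$ from its inputs to its outputs. We assume that, for every input leg $a$ and output leg $b$, with vacuum projections $E_a$ and $E_b$,
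\begin{equation}\label{eq:gate}
\|E_bG_vE_a\|\le\delta\quad\text{on the orthogonal complement of the vacuum.}
\end{equation}
Feed the vacuum into the SW and SE legs at $t=0$, and project the NW and NE legs at $t=n-1$ onto the vacuum. This defines a contraction $\Tc$ from the tensor product of the \emph{in} legs to that of the \emph{out} legs.

\begin{proposition}\label{prop:planar}
If $\theta\le1/4$, then $\|\Tc X\|\le\theta\|X\|$ for all $X$ orthogonal to the vacuum.
\end{proposition}

The proof is in Appendix \ref{app:planar}. The bound does not depend on the size of the network or on the dimensions of the legs.

For each of the $J$ pairs $p$ of lanes, let $\pi_p:\Z^k\to\Z^{k-2}$ forget the two coordinates in $p$. The gates in a fibre of $\pi_p$ form a planar network, called a \emph{slice}, whose transversal legs consist of the other $k-2$ lanes. Condition \eqref{eq:gate} follows from Definition \ref{def:delta}. It still holds if we insert on the wires arbitrary \emph{phases} $E+e^{i\phi}(1-E)$, since these are unitary, fix the vacuum and commute with $E$.

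\subsection{Shadows}

The \emph{shadows} of a history with set of active gates $S$ are the $J$ sets $\Sigma_p=\pi_p(S)$.

\begin{lemma}\label{lem:shadow}
Let $\sigma,\sigma'$ be strings of weights $N,N'$, and insert arbitrary phases in the $n$-step circuit. Prescribe all the shadows, and let $m=\max_p|\Sigma_p|$. The total amplitude of the histories from $\sigma$ to $\sigma'$ with these shadows has modulus at most $2^{Jm}\theta^{m-N-N'}$. At most $2^{(k-1)Jm}$ families of shadows with a given $m$ can occur.
\end{lemma}

\begin{proof}
Fix $p_0$ with $|\Sigma_{p_0}|=m$. For each $p\neq p_0$ use
\[
\mathbf 1\{\pi_p(S)=\Sigma_p\}=\sum_{\Sigma'\subset\Sigma_p}(-1)^{|\Sigma_p\setminus\Sigma'|}\,\mathbf 1\{\pi_p(S)\subset\Sigma'\}.
\]
This produces at most $2^{Jm}$ terms. Each requires certain gates to be inactive, which amounts to inserting $E$ on certain wires. Now $E$ is the average of the two phases with $\phi=0,\pi$. So it suffices to bound the amplitude of the event $\pi_{p_0}(S)=\Sigma_{p_0}$ for a circuit with arbitrary phases.

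A wire between different slices increases a coordinate of $\Z^{k-2}$. We may therefore apply the gates slice by slice, in an order compatible with the coordinatewise order. Every slice acts by a contraction. At most $N+N'$ slices touch an active wire of $\sigma$ or $\sigma'$. Any other slice of $\Sigma_{p_0}$ acts by its operator $\Tc$, restricted to the complement of the vacuum. Proposition \ref{prop:planar} gives a factor $\theta$ for each of these.

For the count, each point of $\Sigma_p$ can be reached, by positive unit steps within $\Sigma_p$, from the image of a gate fed by $\sigma$. Explore $\Sigma_p$ from those images, recording at each point which of its $k-2$ forward neighbours lie in $\Sigma_p$. This leaves at most $\sum_{m'\le m}2^{(k-2)m'}\le2^{(k-1)m}$ choices for each $p$.
\end{proof}

Since $2^{kJ}\le\theta^{-1/2}$, the sum of these moduli over all families with $m\ge m_0$ is at most
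\begin{equation}\label{eq:sum}
2\,\theta^{m_0/2-N-N'} .
\end{equation}

\begin{proposition}\label{prop:window}
\begin{itemize}
\item[(a)] For all $\kappa\ge0$ and $K$, the entries of $P_K\Lc_\kappa^nP_K$ have modulus at most $2\theta^{n/6-2K}$.
\item[(b)] Let $d\ge4$, $n\ge1$, and let $N_0,\dots,N_n\ge1$ have sum $V$. Then
\[
\|\Pi_{N_n}\Lc\,\Pi_{N_{n-1}}\cdots\Lc\,\Pi_{N_0}\|\le\exp\big(C(N_0+N_n)\log V-cV^{3/5}\big).
\]
\end{itemize}
\end{proposition}

\begin{proof}
(a) The operator $e^{-\kappa N}$ is an average of phases: on each wire independently, take $\phi=\pi$ with probability $(1-e^{-\kappa})/2$, and $\phi=0$ otherwise. Each history contains a directed path of $n$ gates. On average over $p$, a fraction $(k-2)/k\ge1/3$ of its steps survives the projection $\pi_p$. So $m\ge n/3$, and \eqref{eq:sum} applies.

(b) A history with these weights has $V$ active wires, so $|S|\ge V/(2k)$. Each coordinate is kept by $\binom{k-1}2$ of the projections. Shearer's form of the Loomis--Whitney inequality \cite{CGFS} therefore gives $|S|^{\binom{k-1}2}\le\prod_p|\Sigma_p|$. As $k\ge5$,
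\[
m\ge|S|^{(k-2)/k}\ge(V/2k)^{3/5}.
\]
So only families of shadows satisfying this bound contribute. For each such family, write
\[
\Pi_{N_t}=\frac1{2\pi}\int_0^{2\pi}e^{-i\phi N_t}e^{i\phi N}\,d\phi
\]
at every intermediate time. Since $e^{i\phi N}$ is a product of phases, Lemma \ref{lem:shadow} bounds the contribution of the family. Now apply \eqref{eq:sum} and Lemma \ref{lem:schur}(a), using $n\le V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
Proposition \ref{prop:window}(a) and \eqref{eq:criterion} give $r(\kappa)\le\theta^{1/6}\le4\delta^{1/240}$, and the last quantity is at most $1/2$ by the choice of $\delta_0$. Let $\delta$ decrease to $\delta(U)$. The remaining assertions are Example \ref{ex:ray} and Lemma \ref{lem:volume}.
\end{proof}

\subsection{From windows to whole profiles}

The gain in Proposition \ref{prop:window}(b) is sublinear in time. We make it additive by applying it on well-chosen time windows.

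\begin{proposition}\label{prop:profile}
Let $d\ge4$. For all $n\ge1$ and $N_0,\dots,N_n\ge1$,
\[
\|\Pi_{N_n}\Lc\cdots\Lc\,\Pi_{N_0}\|\le\exp\Big(C(N_0^2+N_n^2)+Cn-c\sum_{t=0}^nN_t^{1/10}\Big).
\]
\end{proposition}

\begin{proof}
We may assume that consecutive weights differ by a factor of at most $k$. The \emph{volume} of a window $[s,t]\subset[0,n]$ is $V=N_s+\dots+N_t$. Start with $[u,u+1]$. As long as some endpoint other than $0$ or $n$ has weight greater than $\sqrt V$, extend the window by one step at that endpoint. Each extension adds at least $\sqrt V/k$ to $V$, and so at least $1/(3k)$ to $\sqrt V$. The final window therefore satisfies $t-s\le4k\sqrt V$, and
\begin{equation}\label{eq:len}
\sum_{i=s}^tN_i^{1/10}\le5k\,V^{3/5}.
\end{equation}
Its endpoints have weight at most $\sqrt V$, unless they are $0$ or $n$. We have $\sqrt V\log V=o(V^{3/5})$, and $N\log V\le\varepsilon V^{3/5}+C_\varepsilon N^2$ for every $\varepsilon>0$. So Proposition \ref{prop:window}(b) bounds the part of the product belonging to this window by
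\[
\exp\big(C+CN_0^2\mathbf 1_{s=0}+CN_n^2\mathbf 1_{t=n}-cV^{3/5}\big).
\]
The windows obtained from $u=0,\dots,n-1$ cover the real interval $[0,n]$. Take a minimal subcover and number its members from left to right. The even-numbered windows have disjoint interiors, as do the odd-numbered ones. By \eqref{eq:len}, one of these two families has $\sum V^{3/5}\ge(10k)^{-1}\sum_tN_t^{1/10}$. Multiply the bounds over that family, which has at most $n$ members, and bound all other factors by $1$.
\end{proof}

\begin{corollary}\label{cor:heavy}
Let $d\ge4$ and $\rho>0$. For all sufficiently large $K$, all $K'$, all $n\ge1$ and all functions $f:\N\to[0,1]$,
\[
\|P_{K'}(\Lc_fQ_K)^{n-1}\Lc_fP_{K'}\|\le C_{K',\rho}\,\rho^n .
\]
\end{corollary}

\begin{proof}
Sum Proposition \ref{prop:profile} over all profiles with $N_0,N_n\le K'$ and with $N_t>K$ for $0<t<n$. The function $f$ multiplies each term by a number in $[0,1]$. It suffices to choose $K$ with $e^C\sum_{m>K}e^{-cm^{1/10}}\le\rho$.
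\end{proof}

\begin{remark}\label{rem:dim}
The restriction $d\ge4$ enters only through the inequality $(k-2)/k>1/2$, which lets the gain in a window pay for both its endpoints and its length. For $d=3$ the exponent is exactly $1/2$.
\end{remark}

\section{Resonances and their stability}\label{sec:res}

In this section $d\ge4$ and $U\in\Gc$. Put
\[
r_*=\sup_K\ \limsup_{n\to\infty}\|P_K\Lc^nP_K\|^{1/n}.
\]
Example \ref{ex:ray}, Proposition \ref{prop:window}(a) and Lemma \ref{lem:schur} give $0<r_*<1$. Clearly $\rRP\le r_*$. We prove Theorem \ref{thm:main} with $r_*$ in place of $\rRP$, and show along the way that the two are equal.

Fix $r_*^2<\rho'<\rho<r_*$, where $\rho$ may be as close to $r_*^2$ as we like. Let $K$ be given by Corollary \ref{cor:heavy} for the rate $\rho'$, and write $P=P_K$, $Q=Q_K$. We work in a fibre $\xi$, usually omitted from the notation. All estimates are uniform in $\xi$.

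\subsection{Reduction to low weight}

For $f:\N\to[0,1]$ define, on $P\Kc$,
\[
I_f(n)=P(\Lc_fQ)^{n-1}\Lc_fP,\qquad F_f(z)=1-\sum_{n\ge1}z^{-n}I_f(n).
\]
We omit the subscript when $f\equiv1$. By Corollary \ref{cor:heavy}, $F_f$ is holomorphic on $\{|z|>\rho'\}\cup\{\infty\}$ and jointly norm-continuous in $(z,\xi)$. Splitting at successive visits to $P$ gives $F_f(z)^{-1}=\sum_{n\ge0}z^{-n}P\Lc_f^nP$ for large $|z|$. With $H_f(z)=\sum_{n\ge0}z^{-n}(Q\Lc_f)^nQ$, formula \eqref{eq:visit} becomes
\begin{equation}\label{eq:schur}
(1-z^{-1}\Lc_f)^{-1}=H_f+(P+z^{-1}H_f\Lc_fP)\,F_f^{-1}\,(P+z^{-1}P\Lc_fH_f).
\end{equation}

\begin{lemma}\label{lem:fredholm}
The function $F(z)^{-1}$ continues meromorphically to $|z|>\rho$, with principal parts of finite rank. Its poles are exactly the points where $F(z)$ is not invertible. The same holds for $F_f$ whenever $\sup_{|z|\ge\rho,\,\xi}\|F_f-F\|$ is sufficiently small.
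\end{lemma}

\begin{proof}
Let $C(n)=P\Lc^nP$ and $G_m(z)=\sum_{n=0}^mz^{-n}C(n)$. The renewal identity $C(n)=\sum_{j=1}^nI(j)C(n-j)$ gives $FG_m=1-R_m$, where
\[
R_m(z)=\sum_{n=0}^m\ \sum_{j>m-n}z^{-n-j}I(j)C(n).
\]
Since $\rho'>r_*^2$, Lemma \ref{lem:schur}(b) and the definition of $r_*$ give
\[
\|C(n)\chi_m\|\le C\rho'^{\,n}\qquad(0\le n\le m),
\]
with $C$ independent of $m$. This is our substitute for the Lasota--Yorke inequality: off a space of finite dimension, the decay rate is squared. Also $\|I(j)\|\le C\rho'^{\,j}$. Hence, for $|z|\ge\rho$,
\[
\|R_m(z)\chi_m\|\le C(m+1)\sum_{l>m}(\rho'/\rho)^l .
\]
Fix $m$ so that this is at most $1/2$. Then
\[
FG_m=(1-R_m\chi_m)-R_m(P-\chi_m)
\]
is the sum of an invertible holomorphic family and a holomorphic family of finite rank. It equals $1$ at $z=\infty$. By the analytic Fredholm theorem \cite[Theorem VI.14]{RS}, its inverse is meromorphic, with principal parts of finite rank. The function $G_m(FG_m)^{-1}$ is a two-sided inverse of $F$ for large $|z|$. By analytic continuation it is a two-sided inverse wherever it is holomorphic. At its poles $F$ cannot be invertible.

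For $F_f$ use the same $G_m$, and absorb $(F_f-F)G_m$ into the invertible term.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}(a) and (b)}

Take $f\equiv1$ and $K'\ge K$, and multiply \eqref{eq:schur} on both sides by $P_{K'}$. By Corollary \ref{cor:heavy}, all the resulting factors other than $F^{-1}$ are holomorphic and uniformly bounded for $|z|\ge\rho$. Therefore
\[
G^{K'}(z)=\sum_{n\ge0}z^{-n}P_{K'}\Lc^nP_{K'}
\]
continues meromorphically to $|z|>\rho$, and its poles are among those of $F^{-1}$. Conversely, each pole of $F^{-1}$ is a pole of one of its entries, and these entries are generating functions of correlations of strings. So, in $|z|>\rho$, the set $\operatorname{Res}(\xi)$ is the set of poles of $F^{-1}$. Since $\rho>r_*^2$ is arbitrary, this proves the continuation and the finiteness in (a). The expansion follows from Cauchy's formula.

There are no poles with $|z|>r_*$, because the series converges there. Suppose that there is no pole with $|z|=r_*$ for any $\xi$. By compactness there is $\rho''\in(\rho,r_*)$ such that $F^{-1}$ is holomorphic and uniformly bounded on $|z|\ge\rho''$, for all $\xi$. The same is then true of every $G^{K'}$. This gives $\|P_{K'}\Lc^nP_{K'}\|\le C_{K'}\rho''^{\,n}$ for all $K'$, contrary to the definition of $r_*$.

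So some correlation function has a pole of modulus $r_*$. Hence $\rRP=r_*$, and (b) follows.\qed

\subsection{Proof of Theorem \ref{thm:main}(c) and (d)}

Let $f$ be a damping and put $T=Q\Lc_fQ$. Choose $K'\ge K$ with $f(m)\le\rho'$ for $m>K'$. Then $\|Q_{K'}T\|\le\rho'$, while $\|P_{K'}T^nP_{K'}\|\le C_{K'}\rho'^{\,n}$ by Corollary \ref{cor:heavy}. By \eqref{eq:visit}, $T$ has spectral radius at most $\rho'$. Thus $H_f$ is holomorphic on $|z|>\rho'$, and $zF_f(z)$ is the Schur complement of $z-\Lc_f$ onto $P\Kc$. In particular, for $|z|\ge\rho$,
\begin{equation}\label{eq:iff}
z\in\spec\Lc_f(\xi)\iff F_f(z,\xi)\text{ is not invertible}.
\end{equation}

The operator $I_f(n)$ involves only weights up to $k^nK$. So $I_{f_j}(n)\to I(n)$ in norm, for each $n$. Corollary \ref{cor:heavy} dominates the tails uniformly in $j$. Hence
\begin{equation}\label{eq:conv}
\sup_{|z|\ge\rho,\ \xi}\|F_{f_j}(z,\xi)-F(z,\xi)\|\to0 .
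\end{equation}
For large $j$, Lemma \ref{lem:fredholm} and \eqref{eq:schur} show that the resolvent of $\Lc_{f_j}(\xi)$ is meromorphic in $|z|>\rho$, with principal parts of finite rank. This is the first assertion of (c).

Let $|\lambda|>\rho$. If $\lambda\notin\operatorname{Res}(\xi)$, then by \eqref{eq:conv} $F_{f_j}$ is invertible on a fixed neighbourhood of $\lambda$ for large $j$. If $\lambda\in\operatorname{Res}(\xi)$, take a small disc about $\lambda$ whose closure contains no other resonance. On its boundary, $F_{f_j}^{-1}\to F^{-1}$ uniformly. If $F_{f_j}$ were invertible throughout the disc for infinitely many $j$, the maximum principle would make $F^{-1}$ holomorphic at $\lambda$. Together with \eqref{eq:iff}, this proves (c).

By (b) and (c), the lower limit of the spectral radii is at least $r_*$. For $\varepsilon>0$, $F$ is invertible on the compact set $(\{|z|\ge r_*+\varepsilon\}\cup\{\infty\})\times\T^d$. By \eqref{eq:conv}, so is $F_{f_j}$ for large $j$. Hence the upper limit is at most $r_*$. Taking $f_j(m)=e^{-\kappa_jm}$ with $\kappa_j\downarrow0$, and using Lemma \ref{lem:volume}, we obtain \eqref{eq:mori}.\qed

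\appendix

\section{Proof of the planar estimate (Proposition \ref{prop:planar})}\label{app:planar}

We use histories for planar networks exactly as in Section \ref{sec:background}. By density we test $\Tc$ on vectors $X,Y$ which are the vacuum on all but finitely many legs, so that all sums are finite. The \emph{level} of the vertex $(t,y)$, and of its transversal legs, is $y$. We draw time upwards and level eastwards.

\subsection{Reduction}

Let $\Tc_h$ be the sum over the histories whose highest active vertex has level $h$. On either transversal space, let $\Lambda_{\le j}$ project onto the vectors which are the vacuum at all levels above $j$, and put $\Lambda_j=\Lambda_{\le j}-\Lambda_{\le j-1}$. With $\eta=784\,\delta^{1/40}\le1/8$, we will show that
\begin{equation}\label{eq:key}
\|\Tc_h\Lambda_{\le h-m}\|\le\eta^{m+1}\qquad(h\in\Z,\ m\ge0).
\end{equation}
The adjoint network, with time reversed, also satisfies \eqref{eq:gate}. So the same bound holds for $\Lambda_{\le h-m}\Tc_h$. Moreover $\Tc_h=\Lambda_{\le h}\Tc_h\Lambda_{\le h}$, and $\Tc_h$ and its adjoint annihilate the vacuum. For $X$ orthogonal to the vacuum it follows that
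\[
|\langle Y,\Tc X\rangle|\le\sum_{m,m'\ge0}\eta^{\max(m,m')+1}\sum_h\|\Lambda_{h-m'}Y\|\,\|\Lambda_{h-m}X\|\le2\eta\,\|X\|\|Y\|.
\]
Since $2\eta\le\theta$, this proves the proposition.

\subsection{A smoothing estimate}

Let $G(t)$ be the tensor product of the gates at time $t$. Let $W_j(t)$ project onto the event that some vertex $(t,y)$ with $y\ge j$ has an active input. The \emph{evolution with barrier $h$} starts from $\psi_0=X\otimes\text{vacuum}$, and is given by
\[
\psi_{t+1}=G(t)\big(1-W_{h+1}(t)\big)\psi_t .
\]
Here $\psi_t$ includes the unused \emph{in} legs and the \emph{out} legs already produced.

\begin{lemma}\label{lem:smooth}
For $j\le h+1$,
\[
A_j:=\Big(\sum_{0\le t<n}\|W_j(t)\psi_t\|^2\Big)^{1/2}\le7^{\,h+1-j}\|X\| .
\]
\end{lemma}

\begin{proof}
We have $A_{h+1}^2=\|\psi_0\|^2-\|\psi_n\|^2\le\|X\|^2$. Let $j\le h$ and put $\zeta_t=(W_j(t)-W_{j+1}(t))\psi_t$. This vanishes unless $v=(t,j)$ is a vertex, in which case $v$ is active in $\zeta_t$. Let $D_{\rm SE}$ and $D_{\rm NE}$ project onto activity of the corresponding legs of $v$. By \eqref{eq:gate},
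\[
\|\zeta_t\|=\|G(t)\zeta_t\|\le\|D_{\rm NE}G(t)\zeta_t\|+\|D_{\rm SE}\zeta_t\|+\delta\|\zeta_t\| .
\]
An active SE leg comes from an active vertex $(t-1,j+1)$. So $\|D_{\rm SE}\zeta_t\|\le\|W_{j+1}(t-1)\psi_{t-1}\|$ for $t\ge1$, and this term vanishes for $t=0$.

Gates preserve the activity of their vertices. Hence $G(t)\zeta_t$ is the image of $\psi_{t+1}$ under a projection commuting with $D_{\rm NE}$. So $\|D_{\rm NE}G(t)\zeta_t\|\le\|W_{j+1}(t+1)\psi_{t+1}\|$ for $t<n-1$, and it is at most $\|X\|$ for $t=n-1$.

Since $\delta\le1/2$, taking $\ell^2$ norms in $t$ gives $A_j\le5A_{j+1}+2\|X\|$. The lemma follows by downward induction on $j$.
\end{proof}

\subsection{A contour with many turning points}

Let $m\ge1$. Consider a history contributing to $\Tc_h\Lambda_{\le h-m}$, and let $v_0$ be its earliest active vertex of level $h$. The SE and NE legs of $v_0$ are inactive. Let $\Gamma$ be the component of $v_0$ in the planar graph of active non-transversal legs. An earliest vertex of $\Gamma$ must have an active \emph{in} leg, so it has level at most $h-m$.

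Walk along $\Gamma$ by the following rule. On arriving through a leg, leave by the next active leg in the cyclic order SW, SE, NE, NW. Start at $v_0$ as if arriving through its SE leg. The ray east of $v_0$ lies in the unbounded face of $\Gamma$, so this walk traces the boundary of that face. It is periodic, uses no directed edge twice in a period, and reaches a westernmost vertex of $\Gamma$. Therefore its first $m$ directed edges are distinct. Its first $m$ vertices $v_0,\dots,v_{m-1}$ have level greater than $h-m$, so their \emph{in} legs are inactive.

The \emph{pattern} of the history consists of these vertices and the states of their four non-transversal legs. Given $v_0$, there are at most $16^m$ patterns. Call $v_i$ \emph{bad} if its NE or NW leg is inactive, and \emph{good} otherwise. The vertex $v_0$ is bad.

\begin{lemma}\label{lem:bad}
Each pattern has at least $(m+1)/40$ distinct bad vertices.
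\end{lemma}

\begin{proof}
Name each step by its heading. At a good vertex, the rule has these consequences:
\begin{itemize}
\item a SW step is followed by a NW step, and a NW step by a NE step;
\item a NW step is preceded by a SW step, and a SW step by a SE step.
\end{itemize}
Suppose the step leaving $v_i$ heads west and $i\le m-3$. Suppose also that those of $v_{i-1},\dots,v_{i+2}$ with nonnegative index are all good. Then this step belongs to a run SE, SW, NW, NE. The run returns to its starting vertex through the SW leg, and the rule then repeats the SE step. The whole walk is thus a circuit around one square, and it never goes below level $h-2$. This is impossible, since $m\ge3$.

The walk never exceeds level $h$, so at least $m/2$ of its first $m$ steps head west. At least $m/2-2$ of these have $i\le m-3$, and each has a bad vertex at one of the four indices above. An index serves at most four steps, and a vertex occurs at most four times. The number of distinct bad vertices is therefore at least $\max\{1,(m-4)/32\}\ge(m+1)/40$.
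\end{proof}

For $m=0$ we take the pattern to be $v_0$ alone, with its SE and NE legs inactive. The conclusion of Lemma \ref{lem:bad} then holds trivially.

\subsection{Proof of \eqref{eq:key}}

Let $X=\Lambda_{\le h-m}X$. Partition the histories according to $v_0=(t_0,h)$ and the pattern. The walk depends only on the legs at the vertices it visits. So each class is specified by the following conditions, each concerning a single vertex:
\begin{itemize}
\item the vertices above level $h$, and those of level $h$ before time $t_0$, are inactive;
\item the vertices of the pattern are active, with the prescribed states on their legs.
\end{itemize}
Let $t_-\le t_0\le t_+$ be the earliest and latest times in the pattern. Before $t_-$, these conditions give the evolution $\psi_t$ of $X$ with barrier $h-1$. After $t_+$, they give the evolution of $Y$ in the adjoint network with barrier $h$. Let $\varphi_t$ be that evolution just before it undoes the gates at time $t$, and let $W'_j(t)$ be the corresponding projections.

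From $t_-$ to $t_+$, each layer together with its projections is a tensor product of contractions. By \eqref{eq:gate}, the factor at a bad vertex has norm at most $\delta$: for $v_0$ use its SE and NE legs, and otherwise use the \emph{in} leg and the inactive output. At both times $t_\pm$ some vertex of level at least $h-m$ is active. The class therefore contributes at most
\[
\delta^{(m+1)/40}\,\|W_{h-m}(t_-)\psi_{t_-}\|\,\|W'_{h-m}(t_+)\varphi_{t_+}\|
\]
to $|\langle Y,\Tc_hX\rangle|$. Fix the shape of the pattern relative to $v_0$, so that $t_\pm-t_0$ are fixed. Sum over $t_0$, using the Cauchy--Schwarz inequality and Lemma \ref{lem:smooth} for both evolutions. Summing finally over the shapes gives
\[
|\langle Y,\Tc_hX\rangle|\le16^m\,7^m\,7^{m+1}\,\delta^{(m+1)/40}\|X\|\|Y\|\le\eta^{m+1}\|X\|\|Y\| .\qquad\qed
\]

\section{Typical gates (Proposition \ref{prop:haar})}\label{app:haar}

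The functions $\delta(U)$ and $\tr M_U$ are continuous, so $\Gc$ is open. By Example \ref{ex:ray}, it remains to bound $\delta(U)$. Estimates of this type are familiar for random quantum expanders \cite{H}. We include a net argument, passing from projections to general operators in the spirit of \cite{BL}. Constants here depend only on $d$.

Put $D=q^k$ and $R=q^{k-1}$, and fix lanes $i,j$. Let $P,P'$ be projections in the ranges of $E_i,E_j$, identified with nonzero projections on $\C^R$. Write $p=\tau(P)$ and $p'=\tau(P')$, and assume $p\ge p'$; the other case is symmetric. The function
\[
g(U)=\tau(P'UPU^*)^{1/2}=D^{-1/2}\|P'UP\|_{\rm HS}
\]
is $D^{-1/2}$-Lipschitz, and $\mathbb E\,g^2=pp'$. A $1$-Lipschitz function on $\mathrm U(D)$, with the Hilbert--Schmidt metric, deviates from its mean by more than $s$ with probability at most $2e^{-cDs^2}$ \cite{MM}. Hence
\[
\mathbb P\big(|g-\sqrt{pp'}|>s\big)\le Ce^{-cD^2s^2}.
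\]
The projections of rank $pR$ have a $D^{-2}$-net, in operator norm, with at most $\exp(CR^2p\log q)$ elements. Take $s=C_1\sqrt{p\log q}/q$ with $C_1$ large, so that $D^2s^2=C_1^2R^2p\log q$. A union bound over the nets and the ranks shows that, with probability at least $1-Ce^{-R}$, we have $|g-\sqrt{pp'}|\le2s$ for all $P,P'$ simultaneously. On this event,
\begin{equation}\label{eq:proj}
|\tau(P'UPU^*)-pp'|\le C\,\frac{\log q}{q}\sqrt{pp'} .
\end{equation}
Indeed, if $p\le q^2p'$, this follows from $|g^2-pp'|\le4s\sqrt{pp'}+4s^2$. If $p>q^2p'$, both $g^2$ and $pp'$ lie in $[0,p']$, and $p'\le\sqrt{pp'}/q$.

A Hermitian $X$ on $\C^R$ with $\tau(X^2)=1$ has operator norm at most $\sqrt R$, so
\[
X=\int_0^{\sqrt R}(\mathbf 1_{X>u}-\mathbf 1_{X<-u})\,du .
\]
Since $\int_0^\infty2u\,\tau(\mathbf 1_{|X|>u})\,du=1$, the Cauchy--Schwarz inequality gives $\int_0^{\sqrt R}\tau(\mathbf 1_{|X|>u})^{1/2}du\le C\sqrt{\log q}$. Integrating \eqref{eq:proj} in both variables, and splitting general operators into Hermitian parts, we obtain
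\[
|\tau(Y^*UXU^*)-\tau(Y^*)\tau(X)|\le C\,\frac{(\log q)^2}{q}\,\|X\|\|Y\|
\]
for all $X,Y$ in the ranges of $E_i,E_j$. A union bound over $i,j$ completes the proof.\qed

\end{document}
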